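\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thmX}{Theorem}
\newtheorem{corX}[thmX]{Corollary}
\renewcommand{\thethmX}{\Alph{thmX}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}

\newcommand{\Ql}{\mathbf{Q}_\ell}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\dc}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Cubic fourfolds in positive characteristic]{Birational morphisms onto cubic fourfolds\\ in positive characteristic}
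\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every characteristic, that no iterated smooth blow-up of $\bP^4$ admits a birational morphism onto a cubic fourfold without primitive Tate classes.
Assuming elimination of indeterminacy in dimension four, we deduce that the very general cubic fourfold in characteristic $p$ is irrational, and that irrational cubic fourfolds exist over $\overline{\mathbf{F}}_p$.
The proof uses $\ell$-adic quantum cohomology.
It requires neither weak factorization nor the quantum blow-up formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the rationality problem for cubic fourfolds in positive characteristic.
Over $\mathbf{C}$, Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} proved that the very general cubic fourfold is irrational.
They follow a factor of quantum cohomology along a weak factorization \cite{AKMW}, using Iritani's blow-up formula \cite{IritaniBlowup} at each step.
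In characteristic $p$ weak factorization is not available: for fourfolds, its proof uses equivariant resolution in dimension five.
Nor does irrationality pass from a variety to its reductions.

We give an argument that works in all characteristics and needs only a single tower of blow-ups.

\subsection{Cubic fourfolds}

Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$.
For a smooth projective $k$-variety $V$ we put $H(V):=\bigoplus_i \mathrm{H}^{2i}(V,\Ql(i))$.
A \emph{Tate class} is an element fixed by an open subgroup of the Galois group of a finitely generated field of definition.
We call a smooth cubic fourfold $X$ \emph{Tate general} if $\mathrm{H}^4_{\mathrm{prim}}(X,\Ql(2))$ contains no nonzero Tate class.

\begin{thmX}\label{thm:main}
Let $X$ be a Tate general cubic fourfold over $k$.
Let $V$ be a smooth projective fourfold such that $H(V)$ consists of Tate classes, for example $V=\bP^4$, and let $Y\to V$ be a composite of blow-ups along smooth centres.
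Then there is no birational morphism $Y\to X$.
\end{thmX}

In every characteristic $p$, the geometric monodromy of the universal smooth cubic fourfold is Zariski dense in $\mathrm{O}(22)$ \cite[Thm.~11.4.9]{KatzSarnak}.
Thus a cubic whose coefficients are algebraically independent over $\mathbf{F}_p$ is Tate general.
The elements of the arithmetic monodromy group with no root of unity as an eigenvalue form a nonempty open subset.
By Chebotarev's theorem, Tate general cubics therefore also exist over $\overline{\mathbf{F}}_p$.
For explicit examples defined over $\mathbf{F}_2$, see \cite{AddingtonAuel}.

\subsection{Irrationality}

Consider the following statement, \emph{elimination of indeterminacy} for $\bP^4_k$.
\begin{enumerate}
\item[(E)] Every birational map from $\bP^4_k$ to a smooth projective variety becomes a morphism after finitely many blow-ups along smooth centres.
\end{enumerate}

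\begin{corX}\label{cor:main}
Assume \textup{(E)}.
Then every Tate general cubic fourfold over $k$ is irrational.
\end{corX}

Theorem~\ref{thm:main} is unconditional, but we do not prove (E), so \emph{irrationality in characteristic $p$ is obtained only conditionally}.
Statement (E) holds in characteristic zero by Hironaka's theorem, and its analogue for threefolds holds in all characteristics \cite{CossartPiltant}.
It is a weak form of the resolution hypothesis that is customary for fourfolds in characteristic $p$ (cf.\ \cite[Conj.~2.6]{Waldron}).
It would follow from the principalization theorem announced in \cite{Tian}, which we have not verified and do not use.
We do not know whether it can be extracted from the work of Perry--Schreieder \cite{PerrySchreieder} on resolution in large characteristic.

\subsection{Birational morphisms}

Quantum cohomology is a product of local algebras.
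We call such a factor \emph{thin} if its Tate classes span a proper subspace of dimension at most two.
A Tate general cubic has a thin factor, and the first half of the proof transfers it to $Y$.

Nothing is known about the structure of a birational morphism $f:Y\to X$, so we argue locally on $X$.
We show that the quantum product defined by the curves contracted by $f$ always has the cohomology ring of $X$ as a direct factor (Theorem~\ref{thm:split}).
By Gabber's presentation lemma, this reduces to one instance of associativity on a modification of a trivial $\bP^1$-bundle.
For a cubic, the thin factor then separates at first order in the degree, so that only lines have to be counted (Proposition~\ref{prop:cubic}).

\subsection{Torus actions}

The second half shows that a tower of blow-ups has no thin factor.
We realize $Y$, $V$ and the centres as the fixed components $F$ of a $\Gm$-action on one smooth projective fivefold.
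Let $m_F$ be the sum of the normal weights along $F$.
Let $\kappa_F$ be the total dimension of the thin factors of a suitably twisted quantum cohomology of $F$.
We prove
\[ \sum_F m_F\,\kappa_F=0 \]
by computing, in two ways, the determinant of a shift operator on the thin factors (Theorem~\ref{thm:weights}).
Varieties of dimension at most two have $\kappa_F=0$ (Proposition~\ref{prop:surface}), and Theorem~\ref{thm:main} follows.

\subsection{Prior work}

The obstruction is that of \cite{KKPY}, with Tate classes in place of Hodge classes.
See \cite{Guere,CKK} for refinements over $\mathbf{C}$.
Our fivefold is an iterate of the one in \cite{IritaniBlowup}, where shift operators are also the main tool.
These operators go back to Seidel \cite{Seidel} and to \cite{BMO}, and Proposition~\ref{prop:shift} adapts their description in \cite{IritaniShift}.
Proposition~\ref{prop:restrict} is the localization argument of Givental and Brown \cite{Brown}; see \cite{FanLee} for non-isolated orbits.
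The use of sweeping rational curves in Lemma~\ref{lem:local} resembles the proof of the Eliashberg--Floer--McDuff theorem \cite{McDuff}.

In characteristic $p$, stable maps may have non-reduced automorphism groups \cite{AbramovichOort}, so virtual classes of Artin stacks are needed (cf.\ \cite{Poma}).
We use the fundamental classes of quasi-smooth derived Artin stacks constructed by Khan \cite{Khan}, with their functoriality, base change and excess intersection formulas.
Appendix~\ref{sec:app} derives from these the genus zero relations and the localization formula.

\subsection*{Conventions}

Varieties and centres of blow-ups are connected.
Chow groups have rational coefficients, and stable maps have genus zero.
Each argument involves the cohomology of finitely many smooth projective varieties.
We let $G$ be the identity component of the Zariski closure of the Galois group acting on the sum of their spaces $H(-)$.
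The Tate classes are then the $G$-invariants, and algebraic correspondences are $G$-equivariant.

\section{Quantum products}

\subsection{Gromov--Witten invariants}\label{ssec:GW}

Let $V$ be a smooth projective variety.
Denote by $\sM_n(V,\beta)$ the derived stack of $n$-pointed stable maps $u:C\to V$ of numerical class $\beta$.
Integration over its fundamental class defines the invariants $\langle a_1\psi^{k_1},\dots,a_n\psi^{k_n}\rangle_\beta$.

We also need two variants.
If a torus acts on $V$, there are \emph{equivariant} invariants.
If $N$ is a vector bundle on $V$ with a fibrewise $\Gm$-action without zero weight, there are \emph{$N$-twisted} invariants, defined by inserting $e(\RG(C,u^*N))^{-1}$.
These take values in $\Ql(\lambda)$, where $\lambda$ is the equivariant parameter, and the Poincar\'e pairing is replaced by $(a,b)=\int ab/e(N)$.
In all three cases the string, dilaton, divisor, WDVV and topological recursion relations hold (Subsect.~\ref{ssec:axioms}).
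We recall their formal consequences.

Fix ample line bundles $L_i$ and put $Q^\beta=\prod_i Q_i^{L_i\cdot\beta}$.
Write
\[ \dc{\cdots}_\gamma:=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle\cdots,\gamma(\psi),\dots,\gamma(\psi)\rangle_\beta, \]
with $n$ copies of $\gamma$.
For a formal parameter $\tau$ in even cohomology, $(a\star b,c)=\dc{a,b,c}_\tau$ defines a commutative, associative and unital product.
The operator $M(z)$ defined by
\[ (M(z)a,b)=(a,b)+\dc{a,\ b/(z-\psi)}_\tau \]
satisfies
\begin{equation}\label{eq:M}
z\,\partial_b M(z)=M(z)\circ(b\,\star),\qquad (M(z)a,M(-z)b)=(a,b).
\end{equation}
Here $\partial_b$ differentiates $\tau$ in the direction $b$.

The following is Givental's description of the tangent spaces of the Lagrangian cone; see \cite[Thm.~1]{Givental} and \cite[App.~B]{CCIT}.
Its proof uses only the string, dilaton and topological recursion relations.

\begin{prop}\label{prop:givental}
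Consider a twisted theory of $V$.
Let $\gamma(\psi)$ and $v(\psi)$ be power series in $\psi$, $Q$ and further formal parameters, with coefficients in $H(V)\otimes\Ql(\lambda)$.
Assume that $\gamma$ vanishes when $Q$ and these parameters do.
Define $\sigma$ by $(\sigma,b)=\dc{1,b}_\gamma$, and let $M_\sigma$ be the operator $M$ at $\tau=\sigma$.
Then there is a unique $r(z)$, involving no negative powers of $z$, such that
\[ (v(-z),b)+\dc{v(\psi),\ b/(z-\psi)}_\gamma=(M_\sigma(z)r(z),b)\quad\text{for all } b. \]
\end{prop}

\subsection{Relative products}

Put $\Lambda:=\Ql(\!(t)\!)$.
When odd cohomology is involved, we trivialize the Tate twist.

\begin{constr}\label{constr:rel}
Let $g:Y\to U$ be a projective morphism with $Y$ smooth and quasi-projective, and let $L$ be relatively ample.
The three-pointed stable maps of given $L$-degree that are contracted by $g$ form a stack proper over $U$.
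Push its fundamental class forward to $Y\times_UY\times_UY$.
By Poincar\'e duality on $Y$, this cycle defines morphisms
\[ \mathrm{R}g_*\Ql\otimes \mathrm{R}g_*\Ql\to \mathrm{R}g_*\Ql[2i]. \]
Weighting them by $t^{L\cdot\beta}$, we get a product $\circ$ on $\mathrm{H}^*(Y\times_US)\otimes\Lambda$ for every $U$-scheme $S$ of finite type.

The WDVV relation is an identity of cycle classes on the fourfold fibre product over $U$.
Hence $\circ$ is associative, as well as graded commutative and unital.
Since it is defined on the level of complexes, it is $\mathrm{H}^*(S)$-bilinear and natural in $S$, and the Leray spectral sequence of $g$ is multiplicative for it.
The construction commutes with \'etale base change in $U$.
\end{constr}

\subsection{Thin factors}

Let $H$ be a finite-dimensional representation of $G$ and $D$ an integral domain over $\Ql$.
Suppose that $A=H\otimes D$ carries a $G$-equivariant structure of commutative $D$-algebra.
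Let $K$ be an algebraic closure of the fraction field of $D$.
Since $G$ is connected, it fixes the idempotents of $A_K$.
Thus the local factors of $A_K$ are $G$-stable, and they are the joint generalized eigenspaces of the subalgebra $A_K^G$.

\begin{defn}
A local factor $C$ of $A_K$ is \emph{thin} if $C^G\ne C$ and $\dim_K C^G\le2$.
The \emph{thin part} of $A$ is the sum of the thin factors, and $\kappa(A)$ is its dimension.
\end{defn}

By Galois descent, the thin part is defined over the fraction field of $D$.

\begin{lem}\label{lem:spec}
Let $D\to D'$ be a homomorphism of integral domains over $\Ql$, and put $A'=A\otimes_DD'$.
\begin{enumerate}
\item[(i)] If $D\to D'$ is injective, then $\kappa(A')=\kappa(A)$.
\item[(ii)] If $\kappa(A')>0$, then $\kappa(A)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (i) is clear.
For (ii) we may therefore assume $D'=D/\mathfrak p$.
Choose a valuation ring of $K$ dominating $D_{\mathfrak p}$.
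It is henselian with algebraically closed residue field, so the idempotent of a thin factor of $A'$ lifts to an idempotent $e$ over it.
Multiplication by $e$ is a projector on the free modules obtained from $H$ and $H^G$, so its ranks on them are constant.
Thus $(eA_K)^G$ is a proper subspace of $eA_K$ of dimension at most two.
Some local factor of $eA_K$ is then thin.
\end{proof}

\section{Birational morphisms}

In this section $f:Y\to X$ is a birational morphism of smooth projective varieties.
Write $Y$ as the blow-up of an ideal $I$.
After removing its divisorial part, we may assume that $Z=V(I)$ has codimension at least two.
Fix an ample line bundle of the form $L=I\sO_Y\otimes f^*\sO_X(m)$.
For a cohomology class $a$ on a connected scheme, $\chi(a)\in\Lambda$ denotes its component of degree zero.

\subsection{The splitting theorem}

\begin{thm}\label{thm:split}
There is an idempotent $e\in H(Y)\otimes\Lambda$ for the product $\circ$ relative to $f$, with $\chi(e)=1$, such that $a\mapsto f^*a\cup e$ is an isomorphism of rings
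\[ \mathrm{H}^*(X)\otimes\Lambda\ \simeq\ e\circ\bigl(\mathrm{H}^*(Y)\otimes\Lambda\bigr). \]
\end{thm}

We first construct the idempotent locally.

\begin{lem}\label{lem:local}
The variety $X$ is covered by opens $U$ with the following property.
There is an even class $\varepsilon\in \mathrm{H}^*(f^{-1}U)\otimes\Lambda$ with $\chi(\varepsilon)=1$ whose restriction $\varepsilon_x$ to the fibre over any $x\in U(k)$ satisfies
\begin{equation}\label{eq:eps}
\varepsilon_x\circ a=\chi(a)\,\varepsilon_x\qquad\text{for all }a\in \mathrm{H}^*(Y_x)\otimes\Lambda.
\end{equation}
\end{lem}

\begin{proof}
We apply Gabber's presentation lemma \cite[Thm.~3.1.1]{CTHK}.
Every point of $X$ has an open neighbourhood $U$ with an \'etale morphism $\varphi:U\to B\times\bA^1$, where $B$ is open in an affine space, such that:
\begin{itemize}
\item $\varphi$ maps the reduced scheme $Z\cap U$ isomorphically onto a closed subscheme $Z'$ which is finite over $B$;
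\item $\varphi^{-1}(Z')=Z\cap U$.
\end{itemize}
Then $\varphi$ identifies all infinitesimal neighbourhoods of $Z\cap U$ and $Z'$.
So $I|_U$ is the inverse image of an ideal on $B\times\bP^1$ cosupported on $Z'$.
Let $Y'$ be the blow-up of this ideal.
Its base change along $\varphi$ is $f^{-1}U$, and it is isomorphic to $B\times\bP^1$ away from $Z'$.
Hence $Y'$ is smooth.
Polarize it over $B$ by twisting the tautological bundle by $\sO_{\bP^1}(c)$, with $c\gg0$.

Apply Construction~\ref{constr:rel} to $Y'\to B$, recording also the degree over $\bP^1$ by a variable $q$.
We get a product $\star$ which reduces modulo $q$ to the product $\circ$ relative to $B\times\bP^1$.
Let $\xi$ be the inverse image of the point class of $\bP^1$, and write
\[ \xi\star a\equiv\xi\cup a+q\,D(a)\pmod{q^2}. \]
Put $w=D(\xi)$, so that $\xi\star\xi\equiv qw$.
Since $\dim Z'<\dim B$, the general fibre of $Y'\to B$ is $\bP^1$.
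Restricting to it gives $\chi(w)=t^c$.
We let $\varepsilon$ be the inverse image of $t^{-c}w$ on $f^{-1}U$.

Let $x\in U(k)$ have image $b\in B$.
The fibre $Y'_b$ is the union of the strict transform of $\bP^1$ and of finitely many connected fibres of $Y'\to B\times\bP^1$, each meeting it in one point.
By Mayer--Vietoris, every class of positive degree on $Y_x$ is the restriction of a class $a$ of positive degree on $Y'_b$.
We have $\xi\cup a=0$, because $\xi$ is supported at the single point of $Y'_b$ over $\infty$.
The coefficient of $q$ in $(\xi\star\xi)\star a=\xi\star(\xi\star a)$ is therefore
\[ w\circ a=\xi\cup D(a). \]
The right-hand side restricts to zero on $Y_x$.
This proves \eqref{eq:eps} for classes of positive degree, and it is trivial for $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Suppose that two even classes $\varepsilon_x,\varepsilon'_x$ with $\chi=1$ satisfy \eqref{eq:eps}.
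Then $\varepsilon_x=\varepsilon_x\circ\varepsilon_x'=\varepsilon_x'$.
The classes of Lemma~\ref{lem:local} thus glue to an idempotent
\[ \varepsilon\in \mathrm{H}^0(X,\mathcal H)\otimes\Lambda,\qquad \mathcal H:=\textstyle\bigoplus_j\mathrm{R}^jf_*\Ql. \]
By \eqref{eq:eps}, multiplication by $\varepsilon$ on $\mathcal H\otimes\Lambda$ is the projector $a\mapsto\chi(a)\varepsilon$.
So in the Leray spectral sequence we have $\varepsilon\circ E_2=(\mathrm{H}^*(X)\otimes\Lambda)\cdot\varepsilon$, and this is free of rank one over $\mathrm{H}^*(X)\otimes\Lambda$.

The differentials are derivations for $\circ$, and a derivation kills every even idempotent.
Hence $\varepsilon$ is a permanent cycle, and $\varepsilon\circ E_2=\varepsilon\circ E_\infty$.
The kernel of the edge map is a nilpotent ideal, so $\varepsilon$ lifts to an even idempotent $e$.
The map in the statement is a ring homomorphism by bilinearity.
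It is bijective on associated graded groups, hence bijective.
\end{proof}

Note that $e$ restricts to $1$ over $X\smallsetminus Z$, where $\circ$ is the cup product.

\subsection{Lines on a cubic fourfold}

From now on $X\subset\bP^5$ is a Tate general cubic fourfold.
We write $h$ for the hyperplane class and for its inverse image on $Y$.
A plane in $X$ would have degree $1$ and self-intersection $3$, so its class would not be proportional to $h^2$.
Thus $X$ contains no plane.

\begin{lem}\label{lem:lines}
The lines on $X$ that meet $Z$ form a family of dimension at most $3$.
\end{lem}

\begin{proof}
The lines through $x\in X$ lie in the tangent hyperplane section $X\cap T_x$.
This threefold is irreducible, since $\operatorname{Pic}(X)=\mathbf{Z}h$.
So they form a family of dimension at most $2$, with equality only if $X\cap T_x$ is a cone with vertex $x$.
Let $\Sigma$ be the closed set of points where equality holds.
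As $\dim Z\le2$, it suffices to show that $\dim\Sigma\le1$.

Suppose not, and let $x\in\Sigma$.
The set $\Sigma\cap T_x$ is infinite and the Gauss map is finite, so there is $x'\in\Sigma\cap T_x$ with $T_{x'}\ne T_x$.
The line $xx'$ lies in $X$, hence in $T_{x'}$.
Now $X\cap T_x\cap T_{x'}$ has dimension at least two and is a cone with respect to both $x$ and $x'$.
It therefore contains a plane, a contradiction.
\end{proof}

\begin{lem}\label{lem:81}
We have
\[ \sum_{i+j=6}\ \sum_{h\cdot\beta=1}t^{L\cdot\beta}\,\langle h^i,\ h^j\cup e\rangle^Y_\beta=81\,t^m. \]
\end{lem}

\begin{proof}
Only $(i,j)=(2,4),(3,3),(4,2)$ can contribute.
Represent $h^i$ and $h^j$ by general linear subspaces of $\bP^5$.
Meeting them imposes Schubert conditions of total codimension $(i-1)+(j-1)=4$ on a line.
By Lemma~\ref{lem:lines} and Kleiman's theorem on the dimension of general translates \cite{Kleiman}, the lines on $X$ that meet both subspaces avoid $Z$.

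A stable map with $h\cdot\beta=1$ has a line as its image in $X$.
So the refined intersections computing our invariants are supported on stable maps avoiding $f^{-1}(Z)$.
On this open substack the derived moduli stacks for $Y$ and $X$ agree, $e$ pulls back to $1$, and $L\cdot\beta=m$.
The sum is thus $t^m\sum\langle h^i,h^j\rangle_1^X$.

The variety of lines has class $18\sigma_{3,1}+27\sigma_{2,2}$ in $\mathrm{Gr}(2,6)$.
Pairing it with $\sigma_{i-1}\sigma_{j-1}$ gives $18$, $45$ and $18$.
\end{proof}

\subsection{The thin factor}

Let $A_Y$ be $H(Y)\otimes\Lambda[[q]]$ with the small quantum product, in which the class $\beta$ is weighted by $t^{L\cdot\beta}q^{h\cdot\beta}$.

\begin{prop}\label{prop:cubic}
We have $\kappa(A_Y)>0$.
\end{prop}

\begin{proof}
Modulo $q$ the product is $\circ$.
Lift $e$ to an idempotent $\tilde e$ of $A_Y$ and put $B=\tilde e\star A_Y$.
The modules $B^G$ and $B/B^G$ are free over $\Lambda[[q]]$.
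By Theorem~\ref{thm:split} they reduce to
\[ H(X)^G\otimes\Lambda=\Lambda[h]/(h^5)\qquad\text{and}\qquad \mathrm{H}^4_{\mathrm{prim}}(X)\otimes\Lambda. \]
By Nakayama's lemma, $B^G=\Lambda[[q]][h]/(P)$ for a monic quintic $P\equiv h^5\pmod q$.
Moreover $h$ acts on $B/B^G$ by zero modulo $q$.

Let $\mu$ be an eigenvalue of $h$ on $B/B^G$.
Its $q$-adic valuation is at least $1$.
The generalized $\mu$-eigenspace $C$ of $h$ on $B$ is a local factor with $C\ne C^G$, and $\dim C^G$ is the multiplicity of $\mu$ as a root of $P$.
It remains to show that this multiplicity is at most two.

Suppose that it is at least three.
All roots of $P$ have positive valuation, and any three of the five include $\mu$.
Hence the coefficients of $1$, $h$ and $h^2$ in $P$ have valuation greater than $1$, so they are divisible by $q^2$.
In $B$ we then have $h^5\in(qh^3,q^2)$, and consequently $h^7\in(q^2)$.

On the other hand, write $h\star a\equiv h\cup a+qD(a)\pmod{q^2}$ on $A_Y$.
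The seventh cup power of $h$ vanishes, so
\[ \int_Yh^{\star7}\star\tilde e\ \equiv\ q\sum_{i+j=6}\int_Yh^i\cup D(h^j\cup e)\pmod{q^2}. \]
By the divisor equation and Lemma~\ref{lem:81}, the right-hand side is $81\,t^mq$.
This is nonzero, as the coefficients have characteristic zero, and we have a contradiction.
\end{proof}

\section{Torus actions}\label{sec:torus}

Let $T=\Gm$ act on a smooth projective variety $W$.
We assume that the normal bundle of each fixed component $F$ is a sum $N_F=N_F^+\oplus N_F^-$ of bundles of weights $1$ and $-1$, and we put
\[ m_F:=\operatorname{rk}N_F^+-\operatorname{rk}N_F^-. \]
We also assume given a $G$-equivariant $\Ql[\lambda]$-linear isomorphism between the even equivariant cohomology of $W$ and $H[\lambda]$, where $H=H(W)$.

Take the $L_i$ to be $T$-linearized ample bundles forming a basis of $\mathrm{NS}(W)_{\mathbf Q}$.
Let $(\phi_i)$ be a basis of $H^G$ and $\tau=\sum\tau_i\phi_i$.
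Put
\[ D=\Ql[\lambda][[Q,\tau]],\qquad D'=\Ql(\lambda)[[Q,\tau]]. \]
Let $\sA=H\otimes D$ be the equivariant quantum cohomology at $\tau$.
For $\sigma\in H(F)^G\otimes D'$ without constant term, let $\sA_F(\sigma)=H(F)\otimes D'$ be the $N_F$-twisted quantum cohomology of $F$ at $\sigma$.

\begin{thm}\label{thm:weights}
There are elements $\sigma_F\in H(F)^G\otimes D'$, with $\sigma_F\equiv\tau|_F\pmod Q$, such that
\[ \sum_Fm_F\cdot\kappa\bigl(\sA_F(\sigma_F)\bigr)=0. \]
\end{thm}

\subsection{Restriction to the fixed locus}

By localization (Proposition~\ref{prop:loc}), the coefficients of the operator $M_W(z)$ are rational functions of $\lambda$ and $z$.
We expand them at $z=0$.

\begin{prop}\label{prop:restrict}
There are $G$-invariant $\sigma_F\equiv\tau|_F\pmod Q$ and $G$-equivariant linear maps
\[ R_F(z):H\otimes D'[[z]]\to H(F)\otimes D'[[z]], \]
congruent modulo $Q$ to restriction, such that
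\[ (M_W(z)a)|_F=M_F(z)R_F(z)a. \]
Here $M_F$ is the operator of the $N_F$-twisted theory at $\sigma_F$.
\end{prop}

\begin{proof}
A \emph{tail} is a $T$-fixed stable map with an extra marking $\bullet$ which is mapped to $F$ and whose tangent line has nonzero weight.
Tails have positive degree, and form an open and closed part of the fixed stack.
Integrating over this part, put
\[ \Theta_\beta(a_1,\dots,a_n):=e(N_F)\cdot\ev_{\bullet*}\left(\frac{\prod_i\ev_i^*a_i}{e(N^\vir)\,(-\psi_\bullet-\psi)}\right). \]
This is a power series in $\psi$, since $\psi_\bullet$ has nonzero weight.
Set
\[ \gamma=\tau|_F+\sum_{\beta,n}\frac{Q^\beta}{n!}\Theta_\beta(\tau,\dots,\tau),\qquad
v_a=a|_F+\sum_{\beta,n}\frac{Q^\beta}{n!}\Theta_\beta(a,\tau,\dots,\tau). \]

Let $b\in H(F)$, and regard it as the localized class on $W$ which restricts to $b$ on $F$ and to zero on the other components.
We compute $(M_W(z)a,b)$ by localization.
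For a fixed stable map $u$ that contributes, let $C_0$ be the connected component of $u^{-1}(F)$ containing the marking that carries $b$.

If $C_0$ is a point, the whole map is a tail.
These maps, together with the term $(a,b)$, contribute $(v_a(-z),b)$.

Otherwise $C_0$ is a stable map to $F$ with trivial action, and tails are attached to it.
The smoothings of the attaching nodes have nonzero weight.
So this part of the fixed stack is the fibre product over $F$ of the corresponding stacks, up to permutation of the tails.
By the normalization sequence, its virtual normal bundle is
\[ \RG(C_0,u^*N_F)+\sum_{\text{tails}}\bigl(N^\vir_{\text{tail}}-N_F+T_\bullet C_0\otimes T_\bullet C_{\text{tail}}\bigr). \]
These maps therefore contribute the twisted correlator $\dc{v_a(\psi),\,b/(z-\psi)}_\gamma$.

Now apply Proposition~\ref{prop:givental}, and let $R_F(z)a$ be the resulting series $r(z)$.
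Equivariance holds because all operations are induced by algebraic cycles.
The congruences hold because $\gamma\equiv\tau|_F$ and $v_a\equiv a|_F$ modulo $Q$.
\end{proof}

Put $R=\bigoplus_FR_F$.
Restriction to the fixed locus is an isomorphism over $\Ql(\lambda)$.
Hence $R$ is invertible, and the vectors $(\partial\sigma_F/\partial\tau_i)_F$ form a basis of $\bigoplus_FH(F)^G\otimes D'$.

\begin{lem}\label{lem:match}
The isomorphism $R(0)$ identifies the thin part of $\sA$ with the sum of the thin parts of the $\sA_F(\sigma_F)$.
\end{lem}

\begin{proof}
Apply $z\,\partial/\partial\tau_i$ to the identity of Proposition~\ref{prop:restrict}.
Use \eqref{eq:M}, cancel $M_F$, and set $z=0$.
This gives
\[ R_F(0)(\phi_i\star a)=\frac{\partial\sigma_F}{\partial\tau_i}\star R_F(0)(a). \]
So $R(0)$ matches the joint generalized eigenspaces of the $G$-invariant subalgebras on the two sides.
These are the local factors, and $R(0)$ is $G$-equivariant.
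\end{proof}

\subsection{Shift operators}

Let $\theta$ be the substitution $\lambda\mapsto\lambda+z$.
On the localized cohomology $\bigoplus_FH(F)\otimes\Ql(\lambda,z)$, consider
\[ \Delta:=\bigoplus_FQ^{d_F}\,\frac{e(N_F^-)}{\theta\, e(N_F^+)}\;\theta, \]
where the Laurent monomials $Q^{d_F}$ are defined in the following proof.

\begin{prop}\label{prop:shift}
The operator $\mathbf S:=M_W^{-1}\circ\Delta\circ M_W$ and its inverse preserve $H\otimes\Ql[\lambda,z][[Q,\tau]][Q^{-1}]$.
\end{prop}

\begin{proof}
Let $E$ be the quotient of $W\times(\bA^2\smallsetminus0)$ by the diagonal action of $\Gm$.
It is a smooth projective $W$-bundle over $\bP^1$.
Let $\widehat T=T\times\Gm$ act on $E$, the second factor scaling the second coordinate of $\bA^2$, with equivariant parameter $z$.
On the fixed fibres $E_0$ and $E_\infty$ it acts through the characters $\lambda$ and $\lambda-z$, with normal weights $z$ and $-z$.

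Pull back $\tau$ and the $L_i$ along the natural morphism $[E/\widehat T]\to[W/T]$.
This defines $Q^d$ for curve classes $d$ on $E$.
The exponents are bounded below on effective classes of degree one over $\bP^1$.
Each $F$ gives a subvariety $F\times\bP^1\subset E$, with normal bundle $N_F^+\boxtimes\sO(1)\oplus N_F^-\boxtimes\sO(-1)$.
We let $d_F$ be the class of its constant sections.

Summing over classes of degree one over $\bP^1$, put
\[ \Phi(a,b):=\sum_{d,n}\frac{Q^d}{n!}\langle\iota_{0*}a,\ \iota_{\infty*}b,\ \tau,\dots,\tau\rangle^E_d. \]
Its coefficients are polynomials in $\lambda$ and $z$, because $E$ is proper.

We compute $\Phi$ by localization.
A fixed stable map consists of a constant section of some $F\times\bP^1$, together with fixed stable maps to $E_0$ and $E_\infty$.
Either of the latter may be reduced to a marked point.
The section contributes the inverse of $e(N^+_F)\cdot\theta^{-1}e(N_F^+)$.
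The smoothings of the two nodes contribute $1/(z-\psi)$ and $1/(-z-\psi)$.
The motions of the two attaching points along the section cancel the weights $z$ and $-z$ coming from $\iota_{0*}$ and $\iota_{\infty*}$.
By localization on $W$, the sums over the two vertical parts are values of $M_W$.
We obtain
\[ \Phi(a,b)=\sum_FQ^{d_F}\int_F\frac{(M_W(z)a)|_F\cdot\theta^{-1}\bigl((M_W(-z)b)|_F\bigr)}{e(N_F^+)\cdot\theta^{-1}e(N_F^+)}. \]
Thus $\theta\Phi(a,b)=(\Delta M_W(z)a,M_W(-z)b)$, which is $(\mathbf Sa,b)$ by \eqref{eq:M}.
The equivariant Poincar\'e pairing is perfect over $\Ql[\lambda]$, so the claim for $\mathbf S$ follows.

Now form $E$ using the inverse action on $W$.
The same computation replaces $\Delta$ by
\[ \bigoplus_FQ^{-d_F}\,\frac{e(N_F^+)}{\theta^{-1}e(N_F^-)}\;\theta^{-1}=\Delta^{-1}, \]
and gives the claim for $\mathbf S^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weights}}

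Setting $z=0$ in $\mathbf S$, we get a $D[Q^{-1}]$-linear automorphism $S$ of $\sA[Q^{-1}]$.
The operator $\Delta$ commutes with $\partial/\partial\tau_i$.
By \eqref{eq:M}, $\mathbf S$ commutes with $z\,\partial/\partial\tau_i+\phi_i\star$.
Hence $S$ commutes with $\sA^G$, and so it preserves the thin part.
Let $\delta$ be its determinant there.

Both $\delta$ and $\delta^{-1}$ lie in the fraction field of $D$.
They are integral over $D[Q^{-1}]$, being products of eigenvalues of $S$ and $S^{-1}$.
This ring is normal, so $\delta$ is a unit in it.
As the $Q_i$ are prime in $D$, we get
\begin{equation}\label{eq:delta}
\delta=Q^d\,\delta_0,\qquad\delta_0\in D^\times.
\end{equation}
In particular the constant term of $\delta_0$ lies in $\Ql[\lambda]^\times=\Ql^\times$.

On the other hand, Proposition~\ref{prop:restrict} gives
\[ R\,\mathbf S\,R^{-1}=\bigoplus_FQ^{d_F}\,M_F^{-1}\circ\frac{e(N_F^-)}{\theta\,e(N_F^+)}\,\theta\circ M_F. \]
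The left-hand side has no pole at $z=0$, and $M_F\equiv1$ modulo $(Q,\tau)$.
Therefore $R(0)SR(0)^{-1}=\bigoplus_FQ^{d_F}S_F$, where $S_F$ is an endomorphism of $H(F)\otimes D'$ whose constant term is multiplication by $e(N_F^-)/e(N_F^+)$.
This constant term has the single eigenvalue $\pm\lambda^{-m_F}$.

By Lemma~\ref{lem:match}, $S_F$ preserves the thin part of $\sA_F(\sigma_F)$.
Let $\kappa_F$ be the dimension of this part.
The characteristic polynomial of $S_F$ on it divides the full characteristic polynomial.
Since $D'$ is normal, both factors have coefficients in $D'$.
So the determinant of $S_F$ on the thin part lies in $D'$ and has constant term $\pm\lambda^{-m_F\kappa_F}$.
Multiplying over $F$ and comparing with \eqref{eq:delta}, we find that $\lambda^{-\sum m_F\kappa_F}\in\Ql^\times$.
Hence $\sum m_F\kappa_F=0$. \qed

\section{Towers of blow-ups}

\subsection{Centres}

\begin{lem}\label{lem:vanish}
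Let $S$ be a smooth projective surface which is not uniruled, and let $\pi:S\to S_0$ be its minimal model.
If $\pi_*\beta\ne0$, then $[\sM_n(S,\beta)]=0$ for all $n$.
\end{lem}

\begin{proof}
By flat pull-back we may assume $n=0$.
Say $\pi$ is a composite of $r$ point blow-ups.
The $r$-fold ordered blow-ups of $S_0$ form a smooth projective family over a smooth irreducible variety $B$, and $S$ is the fibre over some $b_0\in B$.
The class $\beta$ extends over $B$, being determined by $\pi_*\beta$ and by its degrees on the total transforms $E_i$ of the exceptional curves.
The points of $B$ over which a stable map of class $\beta$ exists form a closed subset $B_\beta$.

Suppose that $B_\beta=B$.
The geometric generic fibre is the blow-up of $S_0$ at $r$ generic points.
No rational curve passes through these points, since $S_0$ is not uniruled.
The image in $S_0$ of a stable map of class $\beta$ is a connected union of rational curves, so it avoids them, and $\beta\cdot E_i=0$.
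As $K_{S_0}$ is nef, the virtual dimension is
\[ -K_S\cdot\beta-1=-K_{S_0}\cdot\pi_*\beta-1<0. \]
The class then vanishes (Subsect.~\ref{ssec:chow}).

Suppose that $B_\beta\ne B$.
Choose a smooth pointed curve $(B',0)\to(B,b_0)$ such that $B'\smallsetminus0$ avoids $B_\beta$.
Let $\sM\to B'$ be the relative derived stack of stable maps.
By base change, $[\sM_0(S,\beta)]$ is the Gysin pull-back of $[\sM]$ along $0\to B'$.
But $\sM$ is supported over $0$.
So this pull-back is multiplication by the first Chern class of the trivial line bundle $T_0B'$, which is zero.
\end{proof}

\begin{prop}\label{prop:surface}
In the setting of Sect.~\ref{sec:torus}, let $F$ be a fixed component of dimension at most two.
Then $\kappa(\sA_F(\sigma))=0$ for every $\sigma$.
\end{prop}

\begin{proof}
There is nothing to prove if $G$ acts trivially on $H(F)$.
This covers points and curves.
It also covers uniruled surfaces, which are dominated by blow-ups of ruled surfaces.
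So let $F=S$ be as in Lemma~\ref{lem:vanish}.

Only stable maps contracted by $\pi$ contribute to the twisted product, and on these all the maps $\pi\circ\ev_i$ agree.
Hence
\[ \pi^*c\star a=\pi^*c\cup(1\star a)=\pi^*c\cup a\qquad\text{for }c\in H(S_0). \]
Let $J$ be the span of the classes $\pi^*c$ with $c$ of positive degree.
It is a nilpotent ideal, and each $a$ acts on it with the single eigenvalue $\chi(a)$, its component of degree zero.
So $J$ is contained in one local factor $C$.

The unit of $C$, the inverse image of an ample class, and the point class are three independent elements of $C^G$.
Thus $C$ is not thin.
Every other factor embeds in the quotient by $J$.
This quotient is spanned by $1$ and the exceptional curves, so $G$ acts trivially on it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Write $Y=Y_s\to\dots\to Y_0=V$, where $Y_i$ is the blow-up of a smooth centre $Z_i\subset Y_{i-1}$ of codimension $r_i\ge2$.

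Let $W_0=V\times\bP^1$, with $T$ acting on $\bP^1$ with tangent weight $1$ at $0$, and identify $Y_0$ with $V\times0$.
Inductively let $W_i$ be the blow-up of $W_{i-1}$ along $Z_i\subset Y_{i-1}$.
The strict transform of $Y_{i-1}$ is $Y_i$, a fixed divisor of normal weight $1$.
The blow-up creates one further fixed component.
It is isomorphic to $Z_i$, and its normal weights are $1$ once and $-1$ with multiplicity $r_i$.

Put $W=W_s$.
By the blow-up formula for equivariant cohomology, it satisfies the assumptions of Sect.~\ref{sec:torus}.
Its fixed components are $Y$, the $Z_i$ and $V\times\infty$, with $m_F$ equal to $1$, $1-r_i$ and $-1$.
The group $G$ acts trivially on $H(V)$, and $\dim Z_i\le2$.
So Theorem~\ref{thm:weights} and Proposition~\ref{prop:surface} give
\begin{equation}\label{eq:zero}
\kappa\bigl(\sA_Y(\sigma_Y)\bigr)=0.
\end{equation}

By the formal inverse function theorem, there is a $\Ql(\lambda)[[Q]]$-algebra map $D'\to\Ql(\lambda)[[Q]]$ sending all the $\sigma_F$ to zero.
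By \eqref{eq:zero} and Lemma~\ref{lem:spec}(ii), the small $N_Y$-twisted quantum cohomology of $Y$ has no thin factor.

We now remove the twist.
In class $\beta$, the twisted product differs from the untwisted one by the factor
\[ \frac{\ev_3^*\,e(N_Y)}{e(\RG(C,u^*N_Y))}=\lambda^{-N_Y\cdot\beta}\,\bigl(1+O(\lambda^{-1})\bigr), \]
where the expression in parentheses acts as a polynomial in $\lambda^{-1}$.
Let $D_Y$ be the completed monoid algebra over $\Ql[\lambda^{-1}]$ of the numerical classes of effective curves on $Y$.
Then the twisted product is obtained from a product on $H(Y)\otimes D_Y$, which is untwisted at $\lambda^{-1}=0$, by the base change
\[ D_Y\to\Ql(\lambda)[[Q]],\qquad\beta\mapsto\lambda^{-N_Y\cdot\beta}Q^\beta. \]
This map is injective, because $\operatorname{Pic}(W)\to\operatorname{Pic}(Y)$ is surjective.
Hence $H(Y)\otimes D_Y$ has no thin factor, by Lemma~\ref{lem:spec}(i).

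Suppose finally that there is a birational morphism $Y\to X$.
Then $A_Y$ is the base change of $H(Y)\otimes D_Y$ along $\lambda^{-1}\mapsto0$, $\beta\mapsto t^{L\cdot\beta}q^{h\cdot\beta}$.
By Lemma~\ref{lem:spec}(ii) it has no thin factor.
This contradicts Proposition~\ref{prop:cubic}. \qed

\medskip
Corollary~\ref{cor:main} follows by applying (E) to a birational map $\bP^4\dashrightarrow X$.

\appendix
\section{Stable maps in positive characteristic}\label{sec:app}

In this appendix we justify the facts about Gromov--Witten invariants used above.
Each is reduced to projective space, where the moduli stack is smooth over $\mathbf Z$.

\subsection{Chow groups}\label{ssec:chow}

The classical stack of stable maps to a projective scheme is a proper quotient stack with finite inertia \cite{AbramovichOort}.
The rational Chow groups of a quotient stack with finite inertia are those of its coarse space \cite[Thm.~3]{EdidinGraham}.
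They therefore vanish in negative degrees and are covariant for all proper morphisms.
Such a stack has a finite cover by a scheme \cite[Thm.~2.7]{EHKV}, and every rational cycle is a direct image from this cover.
So the compatibility of direct images with Gysin maps reduces to the representable case.
Equivariant versions follow by finite-dimensional approximation of the Borel construction.

Quasi-smooth morphisms of derived Artin stacks have Gysin maps and fundamental classes \cite[Constrs.~3.4, 3.6]{Khan}, which act on these Chow groups \cite[Thm.~B.1]{Khan}.
They are compatible with composition and derived base change \cite[Thms.~3.12, 3.13]{Khan}.
Suppose that a square with two parallel quasi-smooth sides is cartesian on classical truncations and has locally free excess sheaf.
Then the two Gysin maps differ by the Euler class of the excess bundle \cite[Prop.~3.15]{Khan}.

\subsection{The genus zero relations}\label{ssec:axioms}

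Embed the smooth variety $V$ in a projective space $P$.
The stack $\sM_n(P)$ is smooth over the stack of prestable curves over $\mathbf Z$.
Its boundary is thus a relative normal crossings divisor, and $\sM_{n+1}(P)\to\sM_n(P)$ is the universal curve.
The following identities of divisor classes come from the stack of curves, so they hold over $\mathbf Z$:
\begin{itemize}
\item the equivalence of the inverse images of the boundary points of $\overline{M}_{0,4}$;
\item the expression of $\psi_1$ as the boundary divisor separating the marking $1$ from $2$ and $3$;
\item the comparison of $\psi$-classes under forgetting a marking.
\end{itemize}

The bundle $N_{V/P}$ is globally generated, so $\mathrm{H}^1(C,u^*N_{V/P})=0$.
Hence $j:\sM_n(V)\to\sM_n(P)$ is a quasi-smooth immersion with normal bundle $\mathrm{H}^0(C,u^*N_{V/P})$, and $[\sM_n(V)]=j^![\sM_n(P)]$.
The derived base change along $j$ of the universal curve is $\sM_{n+1}(V)$.
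That of a gluing map is the gluing map from the derived fibre product $\sM_{n'+1}(V)\times_V\sM_{n''+1}(V)$.

Applying $j^!$ thus transfers the identities above to $V$, as identities in the Chow groups of the moduli stacks.
They give the relations of Subsect.~\ref{ssec:GW} in the usual way, also equivariantly or over a base.
For the twisted theory, note that $\RG(C,u^*N)$ is unchanged by forgetting a marking.
On the boundary it is the sum of the contributions of the two sides, minus the fibre of $N$ at the node.

\subsection{Localization}

Let a torus $T$ act on the smooth projective variety $V$, and choose the embedding $V\subset P$ equivariant.
Fix the degree and the number of markings.
Replace $T$ by its cover given by a sufficiently divisible power map.
Let $\sM(V)^T$ be the homotopy fixed stack \cite[App.~A]{AKLPR}.
It classifies stable maps together with a $T$-action on the pointed curve that makes the map equivariant.
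Its tangent complex is the fixed part of that of $\sM(V)$, and we write $N^\vir$ for the moving part.

\begin{prop}\label{prop:loc}
The morphism $i:\sM(V)^T\to\sM(V)$ is finite.
In localized equivariant Chow groups we have
\[ [\sM(V)]=i_*\bigl(e(N^\vir)^{-1}\cap[\sM(V)^T]\bigr). \]
\end{prop}

\begin{proof}
First let $V=P$, and work over $\mathbf Z$.
The morphism $i$ is representable and separated.
It is of finite type, because the weights of $T$ on the components of the curve are bounded.
For a stable map over a base $S$, an action is a section of a finite $T_S$-scheme of isomorphisms.
Over an algebraically closed field it is unique, as $T$ is reduced and connected.
Over a discrete valuation ring it extends from the generic point, as $T_S$ is normal.
Hence $i$ is finite.

Both $\sM(P)$ and $\sM(P)^T$ are smooth over $\mathbf Z$.
Over $\mathbf Q$ they are Deligne--Mumford, and the formula holds by \cite{GraberPandharipande,AKLPR}.
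The specialization maps of \cite[\S20.3]{Fulton}, applied to Borel constructions, commute with finite direct images and Chern classes.
They also preserve the fundamental classes of these smooth stacks.
So the formula holds for $P$ in every characteristic.

For general $V$ we apply $j^!$, following \cite{GraberPandharipande}.
The square formed by $j$ and $\sM(V)^T\to\sM(P)^T$ is cartesian on classical truncations.
Its excess bundle is the moving part $\mathcal E$ of $\mathrm{H}^0(C,u^*N_{V/P})$.
Hence
\[ j^![\sM(P)^T]=e(\mathcal E)\cap[\sM(V)^T]. \]
Since $N^\vir_V=N^\vir_P-\mathcal E$ in K-theory, the formula for $V$ follows from the formula for $P$.
\end{proof}

\end{document}
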